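\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hom}{\mathrm{H}}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title[Isometry-invariant geodesics and free homotopy classes]{Isometry-invariant geodesics on manifolds with infinitely many free homotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold of dimension at least two whose fundamental group has infinitely many conjugacy classes, for instance one with non-zero first Betti number. We prove that every isometry homotopic to the identity has infinitely many invariant geodesics, except possibly when the isometry is the identity and $M$ is aspherical. In particular, if $M$ is not aspherical, every Riemannian metric on it has infinitely many closed geodesics.
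\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $I$ be an isometry of a closed connected Riemannian manifold $(M,g)$. A non-constant geodesic $\gamma:\R\to M$ is called \textbf{$I$-invariant} if there is $\tau>0$ such that $I(\gamma(s))=\gamma(s+\tau)$ for all $s\in\R$. Two such geodesics are counted as one if they have the same image. For $I=\id$ one recovers the closed geodesics. The variational theory of invariant geodesics was founded by Grove \cite{Gro73,Gro74}, and their iteration theory is due to Grove and Tanaka \cite{GT78,Tan82}.

A multiplicity theorem needs assumptions on both $I$ and $M$. A quarter turn of the square torus has no invariant geodesic, and an irrational rotation of the round $2$-sphere has exactly one. From now on we consider isometries homotopic to the identity. If $M$ is simply connected and its rational cohomology ring is not generated by one element, such an isometry has infinitely many invariant geodesics, by theorems of Tanaka \cite{Tan82} and Vigu\'e-Poirrier and Sullivan \cite{VS76}. For infinite fundamental groups, the same conclusion was known in two situations. Mazzucchelli \cite{Maz14} proved it when $M$ is homeomorphic to a product $M_1\times M_2$ of closed manifolds with $\mathrm{rank}\,\Hom_1(M_1)\neq0$ and $\dim M_2\geq2$. Mazzucchelli \cite{Maz15} and Macarini and Mazzucchelli \cite{MM17} proved it when $\pi_1(M)$ is infinite abelian and $M$ is not a circle.

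For $I=\id$ these two results go back to Bangert and Klingenberg \cite{BK83} and to Bangert and Hingston \cite{BH84}, and further classes of manifolds were treated by Taimanov \cite{Tai85} and by Rademacher and Taimanov \cite{RT18}. On an arbitrary manifold with non-zero first Betti number, Contreras and Mazzucchelli \cite{CM24} obtained infinitely many closed geodesics for generic metrics. The closest work to ours is that of Shelukhin and Zhang \cite{SZ}. They assume that $\pi_1(M)$ has infinitely many conjugacy classes and that some higher homotopy group has non-zero invariants or coinvariants under $\pi_1(M)$. They find infinitely many closed geodesics for bumpy metrics, and for all metrics under a homological condition. They also raise the possibility of treating all non-aspherical manifolds, and point to the non-Noetherian nature of group rings as an obstacle. The recent preprints \cite{OAI26,CDZ26} concern spheres and other rank-one symmetric spaces, and are not used here.

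Our main result requires no product structure, no genericity, and no knowledge of the action of $\pi_1(M)$ on the higher homotopy groups. Recall that $M$ is \textbf{aspherical} when its universal cover $\tM$ is contractible.

\begin{thm}\label{t:main}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension at least two whose fundamental group has infinitely many conjugacy classes, and let $I$ be an isometry homotopic to the identity. If $I\neq\id$, or if $M$ is not aspherical, then there are infinitely many $I$-invariant geodesics.
\end{thm}

The assumption on $\pi_1(M)$ says that there are infinitely many free homotopy classes of loops. It holds whenever the first Betti number is non-zero. To our knowledge, no infinite finitely presented group is known to violate it (see the discussion in \cite{SZ}). Already for $I=\id$, Theorem~\ref{t:main} settles the non-aspherical case suggested in \cite{SZ}, and does so for all metrics.

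The new ingredient is the following statement, which holds for every fundamental group.

\begin{thm}\label{t:hurewicz}
Let $(M,g)$ be a closed connected Riemannian manifold, and $I$ an isometry homotopic to the identity. Suppose that, for some $j\geq2$ and some field $\K$, the Hurewicz image of $\pi_j(\tM)$ spans an infinite-dimensional subspace of $\Hom_j(\tM;\K)$. Then there are infinitely many $I$-invariant geodesics.
\end{thm}

Here are some consequences. The first contains the theorem of \cite{Maz14}, and the second contains those of \cite{Maz15,MM17}.

\begin{cor}\label{c:main}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension at least two, and $I$ an isometry homotopic to the identity. There are infinitely many $I$-invariant geodesics in each of the following cases.
\begin{itemize}
\item[(i)] $M$ is homotopy equivalent to a product of two closed manifolds of positive dimension, and $\pi_1(M)$ is finite or has infinitely many conjugacy classes.
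\item[(ii)] $\pi_1(M)$ is infinite and residually finite.
\item[(iii)] $\dim M=4$, $\pi_1(M)$ is infinite, and either $I\neq\id$ or $M$ is not aspherical.
\end{itemize}
\end{cor}

The proofs go as follows. Suppose that there are only finitely many invariant geodesics. A lemma of Macarini and Mazzucchelli then shows that the high critical levels of the energy carry no low-dimensional topology. We use this twice. In the trivial free homotopy class, it implies that every family of loops in $\tM$ can be shrunk to loops whose diameter is bounded in terms of the dimension of the family. We test this on products of $\dim M+1$ manifolds of fixed dimension and very large genus, and conclude that the first non-zero higher homotopy group of $M$ has a non-zero finite quotient. In the remaining free homotopy classes, such a quotient leads to a contradiction by the method of Bangert and Hingston \cite{BH84}. The test is a cup-length argument of the kind that Gromov \cite{Gro10} used to bound fibers of maps from below. It was suggested by Kropholler's theorem \cite{Kro93} that groups of type $\mathrm{FP}_\infty$ and finite rational cohomological dimension have finite subgroups of bounded order.

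One expects infinitely many invariant geodesics whenever $\pi_1(M)$ is infinite and $\dim M\geq2$. We do not prove this, and two cases remain. The first is that of infinite groups with finitely many conjugacy classes, to the extent that Theorem~\ref{t:hurewicz} and Corollary~\ref{c:main} do not cover it. The second is the classical closed geodesics problem on an aspherical manifold. There, a counterexample would have a fundamental group that is not residually finite and is covered by the conjugates of finitely many cyclic subgroups. For some such hypothetical manifolds, even the existence of a second closed geodesic is unknown \cite{RT22}.

\subsection{Organization of the paper}
Section~\ref{s:preliminaries} fixes the variational setting and states the lemma of Macarini and Mazzucchelli. Section~\ref{s:topology} describes the space of invariant curves when there are only finitely many invariant geodesics. Section~\ref{s:short} contains the cup-length argument and the proof of Theorem~\ref{t:hurewicz}. Theorem~\ref{t:main} and Corollary~\ref{c:main} are proved in Section~\ref{s:proof}.

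\section{Preliminaries}\label{s:preliminaries}

\subsection{The variational setting}
In the rest of the paper, $(M,g)$ is a closed connected Riemannian manifold of dimension $n$, and $I$ is an isometry homotopic to the identity. Let $\Lambda$ be the space of $W^{1,2}_{\mathrm{loc}}$ curves $\zeta:\R\to M$ such that $I(\zeta(s))=\zeta(s+1)$ for all $s$, and let
\[
E:\Lambda\to\R,\qquad E(\zeta)=\int_0^1 g(\dot\zeta(s),\dot\zeta(s))\,\mathrm{d}s.
\]
By \cite{Gro73}, $\Lambda$ is a complete Hilbert manifold, $E$ is smooth and satisfies the Palais--Smale condition, and the critical points of $E$ are the geodesics contained in $\Lambda$. In particular, $E$ attains its minimum on every connected component. We write $\orb(\gamma)$ for the set of time translates of a critical point $\gamma$, and we set $\gamma^k(s)=\gamma(ks)$.

All our proofs are by contradiction, starting from the assumption
\begin{itemize}
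\item[\textbf{(F)}] there are only finitely many $I$-invariant geodesics.
\end{itemize}
By \cite[Theorem~2.4]{Gro74}, these geodesics are then all closed. Each of them, with each of its two orientations, has a parametrization $\gamma\in\Lambda$ of minimal period $p\geq1$, and gives rise to the critical circles $\orb(\gamma^{mp+1})$ for $m=0,1,2,\dots$. Under (F), the critical points of positive energy therefore form finitely many sequences of embedded circles, and the energy tends to infinity along each sequence. In particular, all these circles are isolated in the critical set.

\subsection{Lifting to the universal cover}
Let $\Gamma\cong\pi_1(M)$ be the group of deck transformations of $\tM$, and let $Z(a)$ denote the centralizer of $a\in\Gamma$. We lift a homotopy from $\id$ to $I$ to a homotopy $J_r:\tM\to\tM$, $r\in[0,1]$, with $J_0=\id$. By uniqueness of lifts, each $J_r$ commutes with $\Gamma$. The map $J=J_1$ is an isometry. Since $M$ is compact, the diameters of the tracks $r\mapsto J_r(x)$ are bounded by a constant $D$.

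For $a\in\Gamma$, set
\[
P_a=\big\{\zeta\in W^{1,2}_{\mathrm{loc}}(\R;\tM)\ \big|\ \zeta(s+1)=aJ\zeta(s)\ \ \forall s\in\R\big\}.
\]
This space is connected, because $\tM$ is simply connected. Its projection $\Lambda_a$ is a connected component of $\Lambda$, and $P_a\to\Lambda_a$ is a regular covering with group $Z(a)$. The assignment $a\mapsto\Lambda_a$ is a bijection between the conjugacy classes of $\Gamma$ and the components of $\Lambda$. We denote the lift of $E$ to $P_a$ by $E$ as well.

Each sublevel set $\{E\leq b\}$ meets only finitely many components. Indeed, a curve in it has a lift to some $P_a$ that starts at a point $x$ of a fixed compact set, and then $\dist(x,ax)\leq\sqrt b+D$.

Up to weak homotopy equivalence, $P_a$ is the space of continuous paths $w:[0,1]\to\tM$ with $w(1)=aJw(0)$. Evaluation at $0$ fibers this space over $\tM$, with fiber the based loop space $\Omega\tM$. Since $aJ$ is homotopic to $a$, the homotopy sequence of this fibration contains, for $k\geq2$, the exact sequence
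\begin{equation}\label{e:sequence}
\pi_k(\tM)\xrightarrow{\ 1-a\ }\pi_k(\tM)\longrightarrow\pi_{k-1}(P_a).
\end{equation}
For $I=\id$ this sequence appears in \cite{Tai85,RT22,SZ}.

Finally, we fix a triangulation of $M$ and lift it to $\tM$. We shall often use the following consequence of compactness. For every $\rho>0$ there is a finite subcomplex $K\subset\tM$ such that every subset of $\tM$ of diameter at most $\rho$ lies in $aK$ for some $a\in\Gamma$.

\subsection{Highly iterated critical circles}
The next result is the isometry-invariant version of a technique of Bangert and Klingenberg \cite{BK83}. It is the only place where iteration theory enters.

\begin{lem}[Macarini--Mazzucchelli {\cite[Lemma~4.1]{MM17}}]\label{l:MM}
Let $\gamma\in\Lambda$ be an $I$-invariant geodesic of minimal period $p\geq1$ such that all the circles $\orb(\gamma^{mp+1})$ are isolated in the critical set of $E$, and let $k\geq1$. For all large $m$ and all sufficiently small neighborhoods $V$ of $\orb(\gamma^{mp+1})$, the following holds with $\kappa=E(\gamma^{mp+1})$. If $Q\subset\R^k$ is a compact domain and $u:Q\to\{E<\kappa\}\cup V$ is a continuous map with $u(\partial Q)\cap V=\varnothing$, then there is a homotopy $u_r:Q\to\Lambda$ such that $u_0=u$, $u_1(Q)\subset\{E<\kappa\}$, and $u_r=u$ outside $u^{-1}(V)$. \hfill\qed
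\end{lem}

\section{The space of invariant curves under assumption (F)}\label{s:topology}

\subsection{Sublevel sets}
A pair $(A,B)$ is \textbf{$d$-connected} if, for each $k\leq d$, every map $(D^k,\partial D^k)\to(A,B)$ is homotopic relative to $\partial D^k$ to a map into $B$. The following proposition is the minimax argument of \cite{BH84,MM17}, in the form that we need.

\begin{prop}\label{p:connected}
Assume (F). For every $d\geq1$ there is $b_d>0$ with the following property. If $a\in\Gamma$, $c>b_d$ and $c>\min E|_{\Lambda_a}$, then the pair $(\Lambda_a,\Lambda_a\cap\{E<c\})$ is $d$-connected.
\end{prop}

\begin{proof}
By (F), we can choose $b_d$ so that the conclusion of Lemma~\ref{l:MM} holds, for $k=1,\dots,d$, at every critical circle of energy greater than $b_d$.

There is nothing to prove in degree $0$. Let $u:(D^k,\partial D^k)\to(\Lambda_a,\Lambda_a\cap\{E<c\})$ with $1\leq k\leq d$. Choose $c'\in(b_d,c)$ such that $E\circ u\leq c'$ on $\partial D^k$. Let $\kappa$ be the infimum of $\max E\circ v$ over all maps $v$ homotopic to $u$ relative to $\partial D^k$. We must show that $\kappa<c$, so suppose that $\kappa\geq c$.

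There are finitely many critical circles at level $\kappa$, possibly none. Choose neighborhoods $V_1,\dots,V_q$ of them as in Lemma~\ref{l:MM}, whose closures are pairwise disjoint and contained in $\{E>c'\}$. By the deformation lemma of critical point theory, $u$ is homotopic relative to $\partial D^k$ to a map
\[
v:D^k\to\{E<\kappa\}\cup V_1\cup\dots\cup V_q.
\]
The compact sets $v^{-1}(\overline{V_i})$ are pairwise disjoint and lie in the interior of $D^k$. We enclose them in the interiors of pairwise disjoint compact $k$-dimensional submanifolds $Q_i\subset D^k\setminus\partial D^k$, and apply Lemma~\ref{l:MM} to the restriction of $v$ to each component of each $Q_i$. The resulting homotopies are constant on $\partial Q_i$. Together they deform $v$, relative to $\partial D^k$, to a map into $\{E<\kappa\}$. As $D^k$ is compact, this contradicts the definition of $\kappa$.
\end{proof}

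\subsection{The trivial class}
Let $L\tM=C^0(S^1;\tM)$ be the free loop space of the universal cover.

\begin{lem}\label{l:shrink}
Assume (F). For every $d\geq1$ there is $R_d>0$ such that every map from a finite complex of dimension at most $d$ into $L\tM$ is homotopic to a map whose values are loops of diameter at most $R_d$.
\end{lem}

\begin{proof}
For $\zeta\in P_1$, let $\Phi(\zeta)$ be the loop that follows $\zeta|_{[0,1]}$ and then returns from $J\zeta(0)$ to $\zeta(0)$ along the track $r\mapsto J_{1-r}(\zeta(0))$. The map $\Phi:P_1\to L\tM$ is a weak homotopy equivalence, so every map from a finite complex into $L\tM$ factors through $\Phi$ up to homotopy. Fix $c$ larger than $b_d$ and $\min E|_{\Lambda_1}$. By Proposition~\ref{p:connected} and homotopy lifting, the pair $(P_1,P_1\cap\{E<c\})$ is $d$-connected. If $E(\zeta)<c$, then $\Phi(\zeta)$ has diameter at most $\sqrt c+D$. We can therefore take $R_d=\sqrt c+D$.
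\end{proof}

\subsection{The powers of a minimizing geodesic}

\begin{prop}\label{p:powers}
Assume (F), and that $\Gamma$ has infinitely many conjugacy classes. There is an element $t\in\Gamma$ of infinite order with the following property. For every $d\geq1$ and all sufficiently large $m$, the centralizer $Z(t^m)$ is infinite cyclic and $\pi_k(P_{t^m})=0$ for $k=1,\dots,d$.
\end{prop}

\begin{proof}
The space $\Lambda$ has infinitely many components, and the minimum of $E$ is positive on all but finitely many of them. By (F), there is a closed invariant geodesic $\gamma\in\Lambda$, of minimal period $p$, such that $\gamma^{mp+1}$ minimizes $E$ in its component for infinitely many $m$.

If $\zeta$ minimizes $E$ on $P_a$, then each arc $\zeta|_{[s,s+1]}$ is a shortest path in $\tM$. Indeed, a shorter geodesic from $\zeta(s)$ to $aJ\zeta(s)$ would extend to an element of $P_a$ of lower energy. It follows that a lift $\tilde\gamma$ of $\gamma$ minimizes length on all intervals of length $mp+1$, for infinitely many $m$, and hence on all compact intervals.

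Let $t\in\Gamma$ satisfy $t\tilde\gamma(s)=\tilde\gamma(s+p)$, and let $\ell>0$ be the length of $\gamma|_{[0,p]}$. For $x\in\tM$ and $m,q\geq1$,
\[
q\,\dist(x,t^mx)\geq\dist(x,t^{mq}x)\geq qm\ell-2\,\dist(x,\tilde\gamma(0)).
\]
Letting $q\to\infty$ we obtain $\dist(x,t^mx)\geq m\ell$. Thus $t$ has infinite order, and $E\geq(m\ell-D)^2$ on $\Lambda_{t^m}$ whenever $m\ell>D$.

Now let $a=t^m$, with $m$ so large that $c_0:=\min E|_{\Lambda_a}>b_d$. The set $O$ of minimizers in $\Lambda_a$ is a finite disjoint union of embedded circles. By the Palais--Smale condition, if $c>c_0$ is close enough to $c_0$, then $\Lambda_a\cap\{E<c\}$ lies in a tubular neighborhood of $O$. This neighborhood deformation retracts onto $O$, so Proposition~\ref{p:connected} shows that $(\Lambda_a,O)$ is $d$-connected.

In particular $O$ is a single circle, $\pi_1(\Lambda_a)$ is cyclic, and $\pi_k(\Lambda_a)=0$ for $2\leq k\leq d$. The covering $P_a\to\Lambda_a$ gives a surjection $\pi_1(\Lambda_a)\to Z(a)$ with kernel $\pi_1(P_a)$. Since $Z(a)$ is infinite, this surjection is an isomorphism of infinite cyclic groups, and the proposition follows.
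\end{proof}

\section{Families of short loops}\label{s:short}

\subsection{Proof of Theorem~\ref{t:hurewicz}}
We assume (F), fix $j\geq2$ and a field $\K$, and bound the dimension of the span of the Hurewicz image in $\Hom_j(\tM;\K)$. In this subsection, cohomology has coefficients in $\K$.

For a space $X$, pulling back by the evaluation map $LX\times S^1\to X$ and taking the slant product with $[S^1]$ defines a natural homomorphism
\[
\tau:\Hom^j(X)\to\Hom^{j-1}(LX).
\]
The restriction of $\tau(x)$ to the based loop space is the cohomology suspension of $x$, and we need two of its standard properties. First, it is primitive, that is, additive under concatenation of loops. Second, if $\alpha^\sharp:S^{j-1}\to\Omega X$ is the adjoint of $\alpha:S^j\to X$, then $\langle\tau(x),\alpha^\sharp\rangle=\langle x,\alpha\rangle$, once orientations are chosen suitably.

\smallskip
\noindent\emph{Step 1: the constants.} For $l=0,\dots,n$, let $\mathcal U_l$ be the family of open stars, in the barycentric subdivision of $\tM$, of the barycenters of the $l$-simplexes. The members of each $\mathcal U_l$ are pairwise disjoint, the $n+1$ families together cover $\tM$, and all the stars have diameter at most some constant $\rho$.

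Let $R=R_{(n+1)j}$ be given by Lemma~\ref{l:shrink}. Choose a finite subcomplex $K\subset\tM$ such that every set of diameter at most $2R+\rho$ lies in a translate of $K$, and set
\[
r=1+\dim\Hom^j(K).
\]
We claim that the Hurewicz image spans a space of dimension less than $(n+1)r$. Suppose that it does not. Then there are elements $\alpha_{l,i}\in\pi_j(\tM)$, for $0\leq l\leq n$ and $1\leq i\leq r$, that are linearly independent in $\Hom_j(\tM;\K)$. Choose classes $x_{l,i}\in\Hom^j(\tM)$ such that $\langle x_{l,i},\alpha_{l',i'}\rangle$ is $1$ if $(l,i)=(l',i')$ and $0$ otherwise.

\smallskip
\noindent\emph{Step 2: the test family.} Let $N$ be the connected sum of $r$ copies of $S^{j-1}\times S^1$. This is a closed connected orientable manifold, and its dimension $j$ does not depend on $r$. Let $\mu$ generate $\Hom^j(N)$. Pinching $N$ to the wedge of its summands, and projecting each summand to $S^{j-1}$, gives a map
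\[
\pi:N\to\bigvee_{i=1}^r S^{j-1}.
\]
The fundamental classes of the $r$ spheres pull back to linearly independent classes $\omega_1,\dots,\omega_r\in\Hom^{j-1}(N)$.

Define $u_l=(\alpha_{l,1}^\sharp\vee\dots\vee\alpha_{l,r}^\sharp)\circ\pi:N\to\Omega\tM$, and concatenate these maps to obtain
\[
u:N^{n+1}\to\Omega\tM\subset L\tM,\qquad u(w_0,\dots,w_n)=u_0(w_0)*\dots*u_n(w_n).
\]
Let $\pr_l:N^{n+1}\to N$ be the projection to the factor with index $l$. The two properties of $\tau$ give
\begin{equation}\label{e:pullback}
u^*\tau(x_{l,i})=\pr_l^*\,\omega_i.
\end{equation}
Since $\dim N^{n+1}=(n+1)j$, the map $u$ is homotopic to a map $v:N^{n+1}\to L\tM$ whose values are loops of diameter at most $R$. Equation~\eqref{e:pullback} holds for $v$ as well.

\smallskip
\noindent\emph{Step 3: the covering.} For $U\in\mathcal U_l$, consider the open sets
\[
O_U=\big\{w\in N^{n+1}\ \big|\ v(w)(0)\in U\big\},\qquad O_l=\bigsqcup_{U\in\mathcal U_l}O_U.
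\]
The sets $O_0,\dots,O_n$ cover $N^{n+1}$. We show that $\pr_l^*\mu$ vanishes on $O_l$.

Fix $U\in\mathcal U_l$. All the loops $v(w)$ with $w\in O_U$ lie in a single translate $aK$. Since $r>\dim\Hom^j(aK)$, some non-trivial linear combination $x=\sum_i\lambda_ix_{l,i}$ restricts to zero on $aK$. By naturality of $\tau$, the class $v^*\tau(x)$ vanishes on $O_U$. By~\eqref{e:pullback}, this class is $\pr_l^*\omega$, where $\omega=\sum_i\lambda_i\omega_i\neq0$. Poincar\'e duality on $N$ provides $\omega'\in\Hom^1(N)$ with $\omega\smile\omega'=\mu$. Hence $\pr_l^*\mu$ vanishes on $O_U$.

The class $\omega$ depends on $U$, but $\mu$ does not. As the open sets $O_U$, $U\in\mathcal U_l$, are pairwise disjoint, $\pr_l^*\mu$ vanishes on their union $O_l$.

Thus each $\pr_l^*\mu$ comes from $\Hom^j(N^{n+1},O_l)$, and the product
\[
\pr_0^*\mu\smile\dots\smile\pr_n^*\mu
\]
comes from $\Hom^*(N^{n+1},O_0\cup\dots\cup O_n)=0$. But this product generates the top cohomology of $N^{n+1}$. This contradiction proves the claim, and with it the theorem. \hfill\qed

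\subsection{The first higher homotopy group}
In this subsection we assume (F) and that $M$ is not aspherical. Let $j\geq2$ be the least integer such that $A:=\pi_j(\tM)$ is non-zero. By the Hurewicz and universal coefficient theorems, $A\cong\Hom_j(\tM;\Z)$ and $A\otimes\K\cong\Hom_j(\tM;\K)$ for every field $\K$.

\begin{lem}\label{l:fg}
The $\Z\Gamma$-module $A$ is finitely generated.
\end{lem}

\begin{proof}
We first note a uniform filling property. For every $\rho$ there is $\rho'$ such that every map $S^i\to\tM$, $i\leq j-1$, whose image has diameter at most $\rho$ extends to the disk with an image of diameter at most $\rho'$. Indeed, up to a deck transformation the image lies in a fixed finite subcomplex $K$. Within $K$ the map is homotopic into the $(j-1)$-skeleton of $K$, and this skeleton contracts within a compact subset of $\tM$.

Let $\alpha\in A$. Applying Lemma~\ref{l:shrink} to the adjoint $\alpha^\sharp$, we obtain a map $f:S^{j-1}\times S^1\to\tM$ that represents $\alpha$ in homology and sends each circle $\{z\}\times S^1$ to a set of diameter at most $R_{j-1}$. Triangulate $S^{j-1}$ so finely that $f(\Delta\times S^1)$ has diameter at most $R_{j-1}+1$ for every simplex $\Delta$.

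We extend $f$ over $\Delta\times D^2$ for all simplexes $\Delta$ of dimension at most $j-2$, by induction on the dimension. At each step $f$ is already defined on $\partial(\Delta\times D^2)$, which is a sphere of dimension at most $j-1$. By the filling property, all the diameters involved are bounded independently of $\alpha$. Summing over the coherently oriented $(j-1)$-simplexes $\Delta$, we find
\[
\alpha=\pm\sum_\Delta f_*[\partial(\Delta\times D^2)].
\]
Each summand is carried by a set whose diameter is bounded independently of $\alpha$, hence by a translate of a fixed finite subcomplex $K'$. So the image of the finitely generated group $\Hom_j(K';\Z)$ generates $A$ over $\Z\Gamma$.
\end{proof}

\begin{prop}\label{p:finite_quotient}
There is a prime $q$ such that $A/qA$ is finite and non-zero.
\end{prop}

\begin{proof}
By Theorem~\ref{t:hurewicz}, $A\otimes\K$ is finite-dimensional for every field $\K$. In particular $A/qA$ is finite for every prime $q$. It remains to show that $A$ is not divisible, so suppose that it is.

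Then $A$ surjects onto $A\otimes\Q$, and this finite-dimensional vector space is finitely generated over $\Z\Gamma$ by Lemma~\ref{l:fg}. Choose a basis of it. Since $\Gamma$ is finitely generated, there is an integer $\nu\geq1$ such that $\Z[1/\nu]$ contains the coordinates of the module generators and the entries of the matrices of all the elements of $\Gamma$. Then every vector of $A\otimes\Q$ has coordinates in $\Z[1/\nu]$, which forces $A\otimes\Q=0$.

So $A$ is a torsion group. Being finitely generated over $\Z\Gamma$, it has finite exponent. A divisible group of finite exponent is zero, whereas $A\neq0$.
\end{proof}

\section{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:main}}\label{s:proof}

We shall use a theorem of Borel \cite{Bor83,CR72}: if a compact Lie group acts effectively on a closed aspherical manifold whose fundamental group $\Gamma$ has trivial center, then its natural homomorphism to $\mathrm{Out}(\Gamma)$ is injective. We apply it to the isometry group of $(M,g)$. Since $I$ is homotopic to the identity, and fundamental groups of aspherical manifolds are torsion-free, we obtain:
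\begin{itemize}
\item[\textbf{(B)}] if $M$ is aspherical and $I\neq\id$, then $\Gamma$ has a central element of infinite order.
\end{itemize}
Note also that, if $M$ is aspherical and $n\geq2$, then $\Gamma$ is not infinite cyclic, because $\Hom_n(M;\F_2)\neq0$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume (F), and let $t\in\Gamma$ be given by Proposition~\ref{p:powers}.

Suppose first that $M$ is not aspherical. Let $A=\pi_j(\tM)$ and $q$ be as in Proposition~\ref{p:finite_quotient}. Since $A/qA$ is finite, there are arbitrarily large $m$ such that $t^m$ acts trivially on it. For these $m$, the image of $1-t^m:A\to A$ lies in the proper subgroup $qA$. The exact sequence~\eqref{e:sequence} then gives $\pi_{j-1}(P_{t^m})\neq0$, which contradicts Proposition~\ref{p:powers}.

Suppose now that $M$ is aspherical and $I\neq\id$. By (B) there is a central element $z$ of infinite order. For large $m$, the cyclic group $Z(t^m)$ contains both $t^m$ and $z$. Hence $t^{mk}$ is a power of $z$ for some $k\geq1$. Therefore $\Gamma=Z(t^{mk})$, which is infinite cyclic by Proposition~\ref{p:powers}. This is impossible, as noted above.
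\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
In each case we assume (F) and derive a contradiction.

(i) Let $M$ be homotopy equivalent to $M_1\times M_2$. If $\Gamma$ is finite, then $\tM$ is homotopy equivalent to a product of two simply connected closed manifolds of positive dimension. Its rational cohomology ring is thus not generated by one element. By \cite{Tan82,VS76}, the isometry $J$ has infinitely many invariant geodesics, and they project to infinitely many $I$-invariant geodesics.

If $\Gamma$ has infinitely many conjugacy classes, then $M$ is aspherical by Theorem~\ref{t:main}. So $\pi_1(M_1)$ and $\pi_1(M_2)$ are non-trivial and torsion-free, and every centralizer in their product contains a copy of $\Z^2$. This contradicts Proposition~\ref{p:powers}.

(ii) The group $\Gamma$ has arbitrarily large finite quotients. By Landau's theorem, only finitely many finite groups have a given number of conjugacy classes, so $\Gamma$ has infinitely many conjugacy classes. By Theorem~\ref{t:main}, $M$ is aspherical and $I=\id$. Every non-trivial free homotopy class contains a closed geodesic, so (F) implies that $\Gamma$ is covered by the conjugates of finitely many cyclic subgroups. Barnea, Camina, Ershov and Lewis \cite[Theorem~1.1]{BCEL} proved that an infinite residually finite group with this property is infinite cyclic or infinite dihedral. Neither is the fundamental group of a closed aspherical manifold of dimension at least two.

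(iii) If $M$ is aspherical, then $I\neq\id$. By (B), $\Gamma$ has infinitely many conjugacy classes, and Theorem~\ref{t:main} applies.

If $M$ is not aspherical, let $A=\pi_j(\tM)$ and $q$ be as in Proposition~\ref{p:finite_quotient}. Since $\tM$ is a non-compact $4$-manifold, $j$ is $2$ or $3$. By Poincar\'e duality, the group
\[
\Hom^{4-j}(M;\F_q\Gamma)\cong\Hom^{4-j}_c(\tM;\F_q)\cong A/qA
\]
is finite and non-zero. If $j=3$, this says that $\Gamma$ has finitely many ends and more than one, so $\Gamma$ is virtually infinite cyclic. If $j=2$, consider the exact sequence
\[
0\to\Hom^2(\Gamma;\F_q\Gamma)\to\Hom^2(M;\F_q\Gamma)\to\mathrm{Hom}_\Gamma(A,\F_q\Gamma).
\]
Its last term vanishes, because $A/qA$ is finite and $\F_q\Gamma$ has no non-zero finite submodule. So $\Hom^2(\Gamma;\F_q\Gamma)$ is finite and non-zero, and a subgroup $\Gamma'$ of finite index acts trivially on it. Hence $\Hom^2(\Gamma';\F_q\Gamma')\cong\Hom^2(\Gamma;\F_q\Gamma)$ has a one-dimensional $\Gamma'$-invariant subspace. By a theorem of Bowditch \cite{Bow04}, a finitely presented group with this property is virtually a surface group. For both values of $j$, then, $\Gamma$ is infinite and residually finite, which contradicts (ii).
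\end{proof}

\begin{thebibliography}{BCEL22}

\bibitem[BH84]{BH84} V.~Bangert and N.~Hingston, \emph{Closed geodesics on manifolds with infinite abelian fundamental group}, J. Differential Geom. \textbf{19} (1984), 277--282.

\bibitem[BK83]{BK83} V.~Bangert and W.~Klingenberg, \emph{Homology generated by iterated closed geodesics}, Topology \textbf{22} (1983), 379--388.

\bibitem[BCEL22]{BCEL} Y.~Barnea, R.~Camina, M.~Ershov, and M.~L. Lewis, \emph{On groups that can be covered by conjugates of finitely many cyclic or procyclic subgroups}, arXiv:2210.15746.

\bibitem[Bor83]{Bor83} A.~Borel, \emph{On periodic maps of certain $K(\pi,1)$}, Collected Papers, vol.~III, Springer, 1983, 57--60.

\bibitem[Bow04]{Bow04} B.~H. Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. \textbf{576} (2004), 11--62.

\bibitem[CDZ26]{CDZ26} Z.~Chen, S.~Deng, and H.~Zhang, \emph{Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces}, arXiv:2610.21054.

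\bibitem[CR72]{CR72} P.~E. Conner and F.~Raymond, \emph{Manifolds with few periodic homeomorphisms}, Lecture Notes in Math., vol.~299, Springer, 1972, 1--75.

\bibitem[CM24]{CM24} G.~Contreras and M.~Mazzucchelli, \emph{Closed geodesics and the first Betti number}, arXiv:2407.02995.

\bibitem[Gro10]{Gro10} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal. \textbf{20} (2010), 416--526.

\bibitem[Gro73]{Gro73} K.~Grove, \emph{Condition (C) for the energy integral on certain path spaces and applications to the theory of geodesics}, J. Differential Geom. \textbf{8} (1973), 207--223.

\bibitem[Gro74]{Gro74} K.~Grove, \emph{Isometry-invariant geodesics}, Topology \textbf{13} (1974), 281--292.

\bibitem[GT78]{GT78} K.~Grove and M.~Tanaka, \emph{On the number of invariant closed geodesics}, Acta Math. \textbf{140} (1978), 33--48.

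\bibitem[Kro93]{Kro93} P.~H. Kropholler, \emph{On groups of type $(\mathrm{FP})_\infty$}, J. Pure Appl. Algebra \textbf{90} (1993), 55--67.

\bibitem[MM17]{MM17} L.~Macarini and M.~Mazzucchelli, \emph{Isometry-invariant geodesics and the fundamental group, II}, Adv. Math. \textbf{308} (2017), 671--698; arXiv:1504.05685.

\bibitem[Maz14]{Maz14} M.~Mazzucchelli, \emph{On the multiplicity of isometry-invariant geodesics on product manifolds}, Algebr. Geom. Topol. \textbf{14} (2014), 135--156; arXiv:1307.7404.

\bibitem[Maz15]{Maz15} M.~Mazzucchelli, \emph{Isometry-invariant geodesics and the fundamental group}, Math. Ann. \textbf{362} (2015), 265--280; arXiv:1409.7249.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Infinitely many closed geodesic images on every Riemannian sphere}, preprint, 2026, github.com/openai/math.

\bibitem[RT18]{RT18} H.-B. Rademacher and I.~A. Taimanov, \emph{Closed geodesics on connected sums and 3-manifolds}, arXiv:1809.04588.

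\bibitem[RT22]{RT22} H.-B. Rademacher and I.~A. Taimanov, \emph{The second closed geodesic, the fundamental group, and generic Finsler metrics}, Math. Z. \textbf{302} (2022); arXiv:2011.01909.

\bibitem[SZ23]{SZ} E.~Shelukhin and J.~Zhang, \emph{Remark on non-contractible closed geodesics and homotopy groups}, arXiv:2307.13877, revised version.

\bibitem[Tai85]{Tai85} I.~A. Taimanov, \emph{Closed geodesics on non-simply-connected manifolds}, Russian Math. Surveys \textbf{40} (1985), no.~6, 143--144.

\bibitem[Tan82]{Tan82} M.~Tanaka, \emph{On the existence of infinitely many isometry-invariant geodesics}, J. Differential Geom. \textbf{17} (1982), 171--184.

\bibitem[VS76]{VS76} M.~Vigu\'e-Poirrier and D.~Sullivan, \emph{The homology theory of the closed geodesic problem}, J. Differential Geom. \textbf{11} (1976), 633--644.

\end{thebibliography}

\end{document}
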